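\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\Z{{\mathbb Z}}
\def\L{{\mathcal L}}
\def\C{{\mathcal C}}
\def\H{{\mathcal H}}
\def\Se{{\mathcal S}}
\def\G{{\mathcal G}}
\def\Res{{\mathcal R}}
\def\1{{\bf 1}}
\def\capa{{\rm cap}}
\def\pf{\noindent{\it Proof}. }

\begin{document}

\centerline{\large\bf Cluster explorations of the discrete loop soup:}
\centerline{\large\bf power-law decay at criticality in every dimension $d\ge3$}

\bigskip\bigskip

{\leftskip=2truecm \rightskip=2truecm \small

\noindent{\slshape\bfseries Summary.}
We study percolation of the random walk loop soup on $\Z^d$. On the metric graph, the critical
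phase is understood through the Gaussian free field. No such tool is available at the critical
intensity of the discrete soup. We prove that for every $d\ge3$ its phase transition is
continuous, and that the cluster of the origin reaches distance $R$ with probability at most
$CR^{-\gamma}$, up to and including the critical intensity. Above it, a slab whose thickness is
polynomial in the inverse of the percolation probability already percolates. The same results
hold for Bernoulli percolation to which a loop soup of any positive intensity is added.

\medskip
\noindent{\slshape\bfseries Keywords.} Loop soup, critical percolation, one-arm probability,
gluing inequality.

\medskip
\noindent{\slshape\bfseries 2010 Mathematics Subject Classification.} 60K35, 82B43, 60G50.

}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let $\mu$ be the measure on rooted nearest-neighbour loops of $\Z^d$ which gives mass
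$\frac1n(2d)^{-n}$ to each loop with $n\ge2$ steps. The loop soup at intensity $\alpha$ is the
Poisson point process with intensity $\alpha\mu$. Two vertices are in the same cluster when a
chain of loops joins them. This percolation model goes back to Le Jan and Lemaire \cite{LJL}.
For $d\ge3$ it has a phase transition at some $\alpha_c\in(0,\infty)$, see Chang and Sapozhnikov
\cite{CS}.

Its metric graph version, introduced by Lupu \cite{Lupu}, is critical at $\alpha=\frac12$
\cite{Lupu,CDL}. There the clusters are the sign clusters of a Gaussian free field. Their
exploration has a domain Markov property and a parity structure, described by A\"{\i}d\'ekon
\cite{Aid} and developed by Werner \cite{Wer}. The one-arm probability is now known up to
constants in all dimensions, see \cite{Gao2} and the references therein, and Cai and Ding
\cite{CD} have constructed the scaling limit for $d\in\{3,4,5\}$. All of this rests on exact
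identities which belong to the intensity $\frac12$ and to the metric graph. They give
$\alpha_c\ge\frac12$ for the original discrete model, but they do not describe what happens at
$\alpha_c$.

This paper addresses the discrete model at $\alpha_c$. Write $B_R=[-R,R]^d\cap\Z^d$. Let
$\pi_\alpha(R)$ be the probability that the cluster of the origin is not contained in $B_R$, and
$\theta(\alpha)$ the probability that it is infinite.

\begin{theorem}\label{t:main}
Let $d\ge3$. There exist $\gamma>0$ and $C<\infty$, depending only on $d$, such that
$$
\pi_\alpha(R)\le C R^{-\gamma}\qquad\hbox{for all $\alpha\le\alpha_c$ and all integers $R\ge1$.}
$$
In particular $\theta(\alpha_c)=0$, and the critical cluster of the origin has at least $n$
vertices with probability at most $Cn^{-\gamma/d}$. For $\alpha>\alpha_c$ we have
$\theta(\alpha)\le C(\alpha-\alpha_c)^{\gamma/(d+\gamma)}$.
\end{theorem}

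A single large loop gives $\pi_\alpha(R)\ge c(\alpha)R^{2-d}$, so the decay is never faster
than a power. Theorem \ref{t:main} follows from a finite-size criterion, which we prove for a
larger family of models. Add to the soup an independent Bernoulli bond percolation with
parameter $p\in[0,1)$. We treat the open edges as loops with two steps, and we write $\pi(R)$
and $\theta$ for the corresponding probabilities.

\begin{theorem}\label{t:criterion}
Let $d\ge3$ and let $I\subset(0,\infty)$ be a compact interval. There exist $\gamma>0$ and
$C<\infty$, depending only on $d$ and $I$, with the following property. If $\alpha\in I$,
$p\in[0,1)$ and $\pi(R)>CR^{-\gamma}$ for some integer $R\ge1$, then the loops of diameter at
most $8R$ contained in the slab $\Z^2\times[-4R,4R]^{d-2}$ form an infinite cluster with positive
probability.
\end{theorem}

\begin{corollary}\label{c:mixed}
Let $\alpha\in I$ and $p\in[0,1)$.
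\begin{enumerate}[(1)]
\item If $\theta=0$, then $\pi(R)\le CR^{-\gamma}$ for all $R$. The set of parameters
$(\alpha,p)\in(0,\infty)\times[0,1)$ at which $\theta=0$ is relatively closed.
\item If $\theta>0$, there is $T\le C\theta^{-1/\gamma}$ such that the loops of diameter at most
$T$ in a slab of thickness $T$ percolate.
\end{enumerate}
\end{corollary}

The exponent $\gamma$ that we obtain is small and is not computed. Our estimates degenerate as
$\alpha\to0$, so we prove nothing about Bernoulli percolation alone.

\paragraph{Loop percolation}

Chang and Sapozhnikov \cite{CS} showed that $\pi_\alpha(R)$ has order $R^{2-d}$ when $d\ge5$ and
the mean cluster size is finite. For $d\in\{3,4\}$ they obtained polynomial bounds below an
auxiliary threshold. Betz, Drewitz, Klippel and M\"onch \cite{BDKM} compare the various critical
parameters for $d\ge5$, and show that $\alpha_c>\frac12$ there. Vogel \cite{Vog} finds
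logarithmic corrections for $d=4$ at small intensity. Gao \cite{Gao1} treats $d\in\{3,4,5\}$ below
a threshold defined through the small loops. On the metric graph this threshold is identified
with the critical point, while for the discrete soup it is shown to be at least $\frac12$. To our
knowledge no decay estimate was available at $\alpha_c$ in any dimension, nor throughout
$\alpha<\alpha_c$ for $d\in\{3,4\}$. In the supercritical phase, Chang \cite{Cha} proved the
analog of the Grimmett--Marstrand theorem \cite{GM}. Corollary \ref{c:mixed}(2) adds a polynomial
rate.

\paragraph{Bernoulli percolation and gluing}

Kozma and Nitzan \cite{KN} reduced the absence of percolation at the critical point of Bernoulli
percolation to a conjectured gluing inequality. A recent preprint of OpenAI \cite{OAI} proves a
connection inequality for independent hyperedges and deduces that there is no critical
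percolation on $\Z^3$. We use an inequality of this type, Proposition \ref{p:glue}, and claim no
novelty for it. As far as we know, a power-law bound at criticality is not available for Bernoulli
percolation in the intermediate dimensions. For the slab thickness in that model, see the
exponential bound of \cite{DKT}.

Power-law bounds were proved by Hutchcroft \cite{Hut} for long-range percolation with kernel
$|x|^{-d-a}$, $a<d$. The soup has only of order one loop of size $s$ in each box of side $s$,
which corresponds to the borderline value $a=d$. Moreover, for $d\ge4$ these loops typically miss
a given long path. The main work of the paper is to overcome this last point.

\paragraph{Idea of the proof}

Suppose that $\pi$ decays very slowly below some scale $R$. A random walk of size $s\le R$ then
has a fair chance of touching a cluster of size $R$. We show by induction on $r$ that a cluster
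which crosses an annulus of width $\sqrt{rR}$ is likely to be hit by walks of size $r$.

The induction step is a dichotomy. If small pieces of walk at distance $r$ are often connected,
the crossing cluster collects a dense blob at many places along its way. If they are not, one
loop of size $r$ collects many different clusters, and the crossing cluster contains such a loop.
In both cases the gluing inequality lets us ignore the negative information produced by the
exploration. The use of seeds and layers comes from \cite{GM,KN}.

When $r$ is comparable to $R$, every relevant cluster contains one of a bounded number of large
loops. A counting argument in the spirit of Aizenman, Kesten and Newman \cite{AKN} and Cerf
\cite{Cerf} then gives local uniqueness, and hence percolation.

\bigskip

{\bf Organization of the paper}. Section \ref{s:gen} collects estimates on the loop measure and
defines probes and seeds. Section \ref{s:glue} contains the gluing inequality and the form in
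which we use it. Section \ref{s:flat} draws the consequences of slow decay. The induction is
carried out in Section \ref{s:thick}. Theorem \ref{t:criterion} is proved in Section
\ref{s:criterion}, and the other statements in Section \ref{s:end}.

\section{Generalities on the discrete loop soup}\label{s:gen}

Fix $d\ge3$, $\alpha\in I$ and $p\in[0,1)$. Constants $c,C\in(0,\infty)$ depend only on $d$ and
$I$ and may change from line to line. Distances are taken in the sup norm $|\cdot|$, and $B_r(x)$
is the ball of radius $r$ around $x$ in $\Z^d$. We realize the Bernoulli edges as an additional
Poisson process of two-step loops. Let $\L$ be the Poisson process of all loops, and $\L_\Lambda$
the process of those contained in $\Lambda$. It is finite when $\Lambda$ is finite. We often
identify a loop with its set of vertices.

If $\H$ is a family of finite connected subsets of $\Z^d$ and $S\subset\Z^d$, we denote by
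$\C(S;\H)$ the smallest set which contains $S$ and every member of $\H$ that it meets.

Let $\capa$ be the capacity for simple random walk, so that $\capa(B_k)\le Ck^{d-2}$. We use the
following standard estimates, obtained by cutting a loop at its successive visits to two sets,
see \cite[Section 2]{CS}. For $k\ge1$, $|x|\ge4k$, $A\subset B_k$ and $A'\subset B_k(x)$,
\begin{align}
\mu(\ell\cap A\ne\emptyset,\ \ell\not\subset B_{4k})&\le C\,\capa(A)\,k^{2-d},\label{e:up}\\
\mu(\ell\cap A\ne\emptyset,\ \ell\not\subset B_{4k},\ \ell\subset B_{8k})
 &\ge c\,\capa(A)\,k^{2-d},\label{e:low}\\
\mu(\ell\cap A\ne\emptyset,\ \ell\cap A'\ne\emptyset)
 &\le C\,\capa(A)\,\capa(A')\,|x|^{4-2d}.\label{e:two}
\end{align}
Two-step loops cannot realize any of these three events.

\bigskip

Let $s\ge1$ be an integer and $(Z_t)$ a simple random walk started at $z$. Stop it at the first
time $t$ such that $t=s^2-1$ or $|Z_t-z|=s-1$. The set of visited points is called an
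{\it $s$-probe} and is denoted by $X^s_z$. Probes are independent of the soup unless stated
otherwise. We measure the size of a finite set $A$ at scale $s$ by
$$
\kappa_s(A):=s^{-d}\sum_{z\in\Z^d}P(X_z^s\cap A\ne\emptyset).
$$
This function is increasing, and it is additive on sets at mutual distance at least $2s$. We have
$X_z^1=\{z\}$, and $X^s_z\subset X^r_z$ when $s\le r$ and the same walk is used. Hence
\begin{equation}\label{e:kappa}
\kappa_r(A)\ge (s/r)^d\kappa_s(A)\quad\hbox{for $s\le r$},\qquad\kappa_r(A)\ge r^{-d}|A|.
\end{equation}

\begin{lemma}\label{l:seeds}
There is a constant $c_0\in(0,1]$ such that, for each $s\ge1$, we can split $\L$ with additional
randomness into two independent Poisson processes. The points of the first are marked loops called
{\rm $s$-seeds}. Their intensity $m_s$ is translation invariant and has the following properties.
\begin{enumerate}[(1)]
\item A seed has an anchor $u\in\Z^d$, and anchors have intensity $c_0s^{-d}$ per site. The seed
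lies in $B_{5s}(u)$ and has between $s^2$ and $Cs^2$ steps.
\item A seed is the union of two halves $H_1$ and $H_2$, which contain sets $X_1$ and $X_2$
respectively. Given the anchor $u$, the set $X_1$ is an $s$-probe started uniformly in $B_s(u)$
and is independent of $(H_2,X_2)$. The same holds with the indices exchanged.
\item For every finite set $A$, the seeds such that $X_1$ meets $A$ have mass $c_0\kappa_s(A)$,
and the seeds which meet $A$ have mass at most $C\kappa_s(A)$.
\end{enumerate}
\end{lemma}

\pf For $x,y\in B_{2s}(u)$, consider the paths from $x$ to $y$ in $B_{5s}(u)$ whose number of
steps is in $[s^2,C_*s^2]$, with weight $(2d)^{-1}$ per step. If $C_*$ is a large constant, their
total weight is at least $cs^{2-d}$, by the usual lower bound on the killed heat kernel. We call
connector a path drawn from the normalized weights.

Given $u$, choose $v,z_1,z_2$ independently and uniformly in $B_s(u)$, and run independent probes
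$X_1,X_2$ from $z_1,z_2$. The half $H_1$ consists of a connector from $u$ to $z_1$, the path of
$X_1$, and a connector from the end of this path to $v$. The half $H_2$ goes from $v$ to $u$
through $X_2$ in the same way. Give weight $c_0s^{-d}$ to each $u$. A marked loop with $n$ steps,
rooted at $u$, then has weight at most
$$
Cc_0\,s^{-4d}s^{4(d-2)}(2d)^{-n}=Cc_0\,s^{-8}(2d)^{-n}.
$$
A rooted loop admits at most $(n+1)^3$ markings, and $n\le Cs^2$. So the projection of this
measure on rooted loops is at most $\alpha\mu$ when $c_0$ is small. This gives the splitting, (1),
(2) and the first half of (3).

For a walk $Z$ started at $0$, we have
$\sum_xP((x+Z[0,n])\cap A\ne\emptyset)=E|A-Z[0,n]|$, and $E|A-X_0^s|=s^d\kappa_s(A)$. Cut $Z$
into successive $s$-probes separated by single steps. The mean number of probes needed to cover
$[0,n]$ is at most $C(1+n/s^2)$. By Wald's identity,
$$
E|A-Z[0,n]|\le C(1+n/s^2)s^d\kappa_s(A).
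$$
A loop with $n$ steps which meets $A$ does so in the first half of its duration or in the second.
The remaining half closes the loop with probability at most $Cn^{-d/2}$. Therefore the loops with
at least $s^2$ steps which meet $A$ have $\mu$-mass at most
$$
C\sum_{n\ge s^2}n^{-1-d/2}\,\frac n{s^2}\,s^d\kappa_s(A)\le C\kappa_s(A).\qquad\Box
$$

\section{The gluing inequality}\label{s:glue}

Let $V$ be a finite set. Each subset $e\subset V$, called a hyperedge, is open with probability
$p_e$, independently of the others. Let $C_x$ be the cluster of $x$. The next result is an
inequality of the kind conjectured in \cite{KN} and proved in \cite{OAI}. The proof follows our
recollection of the strategy of \cite{OAI}, which combines a triangular system of conditioned
connection probabilities with the alternate resampling of van den Berg, H\"aggstr\"om and Kahn
\cite{BHK}. We give it in full so as to have the exact form that we need.

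\begin{proposition}\label{p:glue}
Let $o\in V$, let $A\subset V$ be nonempty, and let $F\ge0$ be an increasing function on subsets
of $V$. Then
$$
E[F(C_o)]\ge P(o\leftrightarrow A)\,\min_{a\in A}E[F(C_a)].
$$
\end{proposition}

\pf By continuity we may suppose that $p_e<1$ for all $e$. Write $A=\{a_1,\dots,a_m\}$ and
$C_k=C_{a_k}$. Let $Q_k$ be the event that $C_k$ avoids $a_1,\dots,a_{k-1}$, and let $E_k$ be the
expectation given $Q_k$. For a function $F$ on the sets which contain $a_k$ and avoid
$a_1,\dots,a_{k-1}$, put
$$
u_{k,F}(y):=E_k[F(C_k)\1_{\{y\in C_k\}}],\qquad y\in V.
$$
The matrix $(u_{k,1}(a_j))_{j,k}$ is triangular with unit diagonal. Hence there are unique real
numbers $w_1,\dots,w_m$ such that the linear form
$$
\Res u:=u(o)-\sum_jw_ju(a_j)
$$
vanishes on all the functions $u_{k,1}$. We claim that
\begin{equation}\label{e:claim}
\Res u_{k,F}\ge0\qquad\hbox{for every $k$ and every increasing $F$.}
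\end{equation}

Let us first deduce the proposition. Apply \eqref{e:claim} to $F=-\1_J$, where $J$ is the
collection of sets which avoid $a_{k+1},\dots,a_m$. On $A$, the function $u_{k,\1_J}$ vanishes
except at $a_k$, where it is positive. So $w_ku_{k,\1_J}(a_k)\ge u_{k,\1_J}(o)\ge0$, and
$w_k\ge0$. Next, for any $F$,
$$
E[F(C_y)\1_{\{y\leftrightarrow A\}}]=\sum_kP(Q_k)\,u_{k,F}(y).
$$
Taking $F=1$ and applying $\Res$ gives $\sum_jw_j=P(o\leftrightarrow A)$. Taking $F$ increasing
gives $E[F(C_o)\1_{\{o\leftrightarrow A\}}]\ge\sum_jw_jE[F(C_j)]$, which proves the proposition.

We prove \eqref{e:claim} by downward induction on $k$. For $M\subset V$, let $C_k^M$ be the
cluster of $a_k$ and $D^M$ the cluster of $\{a_1,\dots,a_{k-1}\}$, when the hyperedges meeting $M$
are deleted. Write $D=D^\emptyset$ and
$$
f(M):=E[F(C_k^M)],\qquad TF(M):=E[f(D^M)].
$$
The function $f$ is decreasing, so $TF$ is increasing. Conditionally on a cluster, the hyperedges
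which do not meet it keep their law. Thus $E_k[F(C_k)\,|\,D]=f(D)$ and
$E_k[f(D)\,|\,C_k]=TF(C_k)$.

On $Q_k$, a vertex $y$ lies in $D$, or in $C_k$, or in $C_j$ for a unique $j>k$ such that $Q_j$
holds, or else it is not connected to $A$. Since $F(C_k)-f(D)$ is orthogonal to functions of $D$,
\begin{align*}
u_{k,F}(y)-u_{k,TF}(y)&=E_k[(F(C_k)-f(D))\1_{\{y\in C_k\}}]\\
&=E_k[(f(D)-F(C_k))\1_{\{y\not\leftrightarrow A\}}]
+\sum_{j>k}E_k[(f(D)-F(C_k))\1_{Q_j}\1_{\{y\in C_j\}}].
\end{align*}
The first term vanishes for $y\in A$. It is nonnegative for $y=o$, by the Harris inequality
applied conditionally on $D$. So $\Res$ is nonnegative on it.

In the term of index $j$, condition on $C_j=M$. This term becomes
$\frac{P(Q_j)}{P(Q_k)}u_{j,g}(y)$, where
$$
g(M):=E\big[(f(D^M)-F(C_k^M))\1_{\{a_k\notin D^M\}}\big]
=E\big[(F(C_k^{D^M})-F(C_k^M))\1_{\{a_k\notin D^M\}}\big].
$$
The second equality holds because the event $\{D^M=M'\}$ depends only on hyperedges meeting $M'$.
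When $a_k\notin D^M$, we have $C_k^M\subset C_k^{D^M}$, so the last integrand is nonnegative. When
$M$ increases, $D^M$ and $C_k^M$ decrease, so the integrand increases. Hence $g$ is increasing,
and $\Res u_{j,g}\ge0$ by the induction hypothesis.

We have shown that $\Res u_{k,F}\ge\Res u_{k,TF}$. Now $T$ is a Markov kernel on a finite set, and
from every state it charges the state $\{a_k\}$. So $T^nF$ converges to a constant, and
$\Res u_{k,F}\ge\lim_n\Res u_{k,T^nF}=0$. $\Box$

\bigskip

A single vertex is rarely in a large cluster, whereas a seed often is. We will therefore apply the
inequality with seeds in the role of the set $A$.

\begin{lemma}\label{l:glue}
Let $s\ge1$, let $U$ be a finite set, and let $\Lambda$ be a finite set containing the
$7s$-neighbourhood of $U$. Let $\mathcal F$ be an increasing collection of subsets of $\Z^d$.
Suppose that
$$
P(\C(X^s_z;\L_\Lambda)\in\mathcal F)\ge\lambda\qquad\hbox{for all $z$ within distance $3s$ of $U$.}
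$$
Then for every finite nonempty set $S$ and every finite family $\H$ of finite connected sets, the
set $\C:=\C(S;\H\cup\L_\Lambda)$ satisfies
$$
P(\C\in\mathcal F)\ge c\lambda^3\,P(\kappa_s(\C\cap U)\ge1).
$$
\end{lemma}

\pf Let $\Se$ be the process of $s$-seeds anchored within distance $2s$ of $U$. They lie in
$\Lambda$. Let $\C^0$ be the cluster of $S$ when these seeds are removed. It is independent of
$\Se$. Let $M$ be the mass, under the intensity of $\Se$, of the seeds which meet $\C^0$.

Suppose that $\kappa_s(\C\cap U)\ge1$. Either a seed of $\Se$ meets $\C^0$, or $\C=\C^0$, in which
case $M\ge c_0$ by Lemma \ref{l:seeds}(3). Hence
\begin{equation}\label{e:seedless}
E[M\wedge1]\ge c\,P(\kappa_s(\C\cap U)\ge1).
\end{equation}

For a set $X$, let $h(X,\Se):=P(\C(X;\L_\Lambda)\in\mathcal F\,|\,\Se)$. Call a seed $\ell\in\Se$
useful if $h(\ell,\Se\setminus\{\ell\})\ge\lambda/2$. Given $\Se$, we have a model of independent
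hyperedges, in which $S$, the members of $\H$ and the seeds of $\Se$ are open with probability
one. Apply Proposition \ref{p:glue} to it, taking for $A$ the vertices of the useful seeds. After
averaging over $\Se$, we get
$$
P(\C\in\mathcal F)\ge\tfrac\lambda2\,P(\C^0\hbox{ meets a useful seed}).
$$

Condition on $\C^0$. By symmetry we may suppose that the seeds whose first half meets $\C^0$ have
mass at least $M/2$. Thin them independently so that their mass becomes $M':=(M/2)\wedge1$, and
let $Y$ be the number of retained seeds which are useful. Given the anchor and $H_1$, the set
$X_2$ is a probe started within distance $3s$ of $U$. So $h(X_2,\Se)$ has mean at least $\lambda$,
and it is at least $\lambda/2$ with probability at least $\lambda/2$. The Mecke formula gives
$E[Y]\ge M'\lambda/2$. Also $E[Y^2]\le M'+M'^2\le2M'$. Therefore $P(Y>0)\ge M'\lambda^2/8$, and we
conclude with \eqref{e:seedless}. $\Box$

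\section{Flat scales}\label{s:flat}

Let $0<\gamma\le\frac1{10}$. We say that an integer $R$ is {\it $\gamma$-flat} if
$$
\pi(k)\le(R/k)^\gamma\,\pi(R)\qquad\hbox{for all integers $1\le k\le R$.}
$$
For $s\le L$, set $q(s,L):=P(\C(X_0^s;\L_{B_{8L}})\not\subset B_L)$.

\begin{lemma}\label{l:flat}
Let $R$ be $\gamma$-flat and $1\le s\le L\le R/2$.
\begin{enumerate}[(1)]
\item We have $q(s,L)\ge c(s/R)^{2\gamma}$.
\item For all $\delta>0$ and $K\ge1$ there are $\gamma_1>0$ and $R_1$, depending only on
$d,I,\delta,K$, such that $q(s,L)\ge1-\delta$ if moreover $\gamma\le\gamma_1$, $R\ge R_1$ and
$s\ge R/K$.
\end{enumerate}
\end{lemma}

\pf Let $\bar q$ be defined as $q(s,L)$, but with all the loops of $\L$. Condition on
$A:=\C(X_0^s;\L_{B_{4L}})$. If $A\not\subset B_L$, both events occur. If $A\subset B_L$, then by
\eqref{e:up} and \eqref{e:low} both have conditional probability of order $\capa(A)L^{2-d}$, and
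both fail with conditional probability at least $c$. Hence
$$
q(s,L)\ge c\bar q,\qquad 1-q(s,L)\le C(1-\bar q).
$$
Let $\G$ be the set of vertices $x$ whose cluster in $\L$ is not contained in $B_R(x)$. Then
$\bar q\ge P(X_0^s\cap\G\ne\emptyset)$, and it suffices to bound this last probability.

Put $\psi(x):=P(0\in\G,\,x\in\G)/\pi(R)^2$. Let $k$ be an integer with
$1\le k\le\min(R,|x|/4)$. Let $A$ and $A'$ be the clusters of $0$ in $\L_{B_k}$ and of $x$ in
$\L_{B_k(x)}$. They are independent. Let $\rho$ be the conditional probability that a loop not
contained in $B_k$ meets $A$, and define $\rho'$ likewise. Then $E[\rho]=\pi(k)$, and
$\rho\ge c\,\capa(A)k^{2-d}$ by \eqref{e:low}.

If $0$ and $x$ are in $\G$, both of these events occur. Either one loop meets both $A$ and $A'$,
or the two events are realized by disjoint, hence independent, families of loops. By
\eqref{e:two}, the conditional probability is at most $\rho\rho'(1+C(k/|x|)^2)$. Thus
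\begin{equation}\label{e:psi}
\psi(x)\le(R/k)^{2\gamma}\big(1+C(k/|x|)^2\big).
\end{equation}
For $|x|<4$ we have $\psi(x)\le1/\pi(R)\le CR^\gamma$, because $\pi(1)\ge c$. Altogether
$\psi(x)\le C(1+R/(1+|x|))^{2\gamma}$ for all $x$. Since $E[(1+|Z_t|)^{-1}]\le C(t+1)^{-1/2}$,
Jensen's inequality gives, for $j\in\{1,2\}$ and $n\le R^2$,
\begin{equation}\label{e:avg}
\frac1{n^2}\sum_{0\le t,t'<n}E[\psi(Z_t-Z_{t'})^j]\le C(R/\sqrt n)^{2j\gamma}.
\end{equation}

Let $Y$ be the number of times at which the walk is in $\G$, up to and including the time at which
the probe stops. Then $E[Y]\ge cs^2\pi(R)$, and $E[Y^2]\le Cs^4\pi(R)^2(R/s)^{2\gamma}$ by
\eqref{e:avg}. This proves (1).

For (2), fix $\eta\in(0,\frac14)$. Let $n=\lfloor\eta s^2\rfloor$ and
$k=\lfloor\eta^2\sqrt n\rfloor$, and now let $Y=\sum_{t<n}\1_{\{Z_t\in\G\}}$. The first $n$ steps
belong to the probe except with probability $C\eta$. For $R$ large, $R/k$ is bounded in terms of
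$K$ and $\eta$. We choose $\gamma_1$ so that $(R/k)^{4\gamma_1}\le1+\eta$.

When $|Z_t-Z_{t'}|\ge k/\eta$, we have $\psi(Z_t-Z_{t'})\le1+C\eta$ by \eqref{e:psi}. The expected
proportion of the other pairs $(t,t')$ is at most $C\eta$. By \eqref{e:avg} and the
Cauchy--Schwarz inequality, they contribute at most $C\sqrt\eta$ to the average of $\psi$. Hence
$E[Y^2]\le(1+C\sqrt\eta)E[Y]^2$, so $P(Y=0)\le C\sqrt\eta$. It remains to take $\eta$ small.
$\Box$

\section{Crossing clusters are thick}\label{s:thick}

An {\it annulus of width $w$} is a set $U=B_{b}\setminus B_a$, where $0\le a<b$ are integers with
$b-a\ge w$. An {\it exploration} of $U$ is given by a nonempty set $S\subset B_a$ and a finite
family $\H$ of finite connected sets. Its cluster is $\C:=\C(S;\H\cup\L_U)$, and we say that $\C$
{\it crosses} $U$ if $\C\not\subset B_b$.

\begin{definition}
Property ${\sf T}(s,w)$ holds if, for every annulus $U$ of width $w$ and every exploration of $U$,
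$$
P\big(\C\hbox{ crosses }U,\ \kappa_s(\C\cap U)<1\big)\le\tfrac12.
$$
\end{definition}

By conditioning, $S$ and $\H$ may be random, provided that they are independent of $\L_U$. In
particular, we can apply the property to a smaller annulus, by putting into $\H$ the loops which
are not contained in it. A crossing cluster has at least $w$ vertices in $U$. So \eqref{e:kappa}
shows that
\begin{equation}\label{e:base}
{\sf T}(s,w)\hbox{ holds whenever }w\ge s^d.
\end{equation}

\begin{lemma}\label{l:layers}
Let $w\ge1$.
\begin{enumerate}[(1)]
\item Suppose that $P(\C\hbox{ crosses }U,\ \kappa_s(\C\cap U)<1)\le1-\rho$ for all explorations
of all annuli of width $w$. Then, for every integer $J\ge1$, this probability is at most
$(1-\rho)^J$ for annuli of width $2Jw$.
\item Let $\rho\le\frac14$. Suppose that $P(\kappa_s(\C\cap U)\ge1)\ge\rho$ whenever $U$ has width
$w$ and $\C$ crosses $U$ with probability at least $\frac34$. Then ${\sf T}(s,4w/\rho)$ holds.
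\end{enumerate}
\end{lemma}

\pf (1) Choose disjoint annuli $U_1,\dots,U_J\subset U$ of width $w$, numbered from the inside.
Condition on the loops of $\L_U$ which lie in none of them, and add these loops to $\H$. Let
$\C_j$ be the cluster of $S$ in $\H\cup\L_{U_1}\cup\dots\cup\L_{U_j}$. If $\C_j$ does not cross
$U_j$, it meets no loop of the later annuli, so $\C=\C_j$. Therefore, on the event considered,
each $\C_j$ crosses $U_j$ and satisfies $\kappa_s(\C_j\cap U_j)<1$. We reveal
$\L_{U_1},\L_{U_2},\dots$ in turn and use the assumption at each step.

(2) The assumption of (1) holds, since $\max(\frac34,1-\rho)=1-\rho$. Take $J=\lceil1/\rho\rceil$.
$\Box$

\bigskip

We fix the exponents
$$
\sigma=\frac1{4d},\quad a_1=\frac\sigma{4d},\quad \beta=\frac{a_1}{10},\quad
a_2=\frac \beta{2d^2},\quad\varepsilon=\frac{a_2}{10},\quad\gamma_0=\frac\varepsilon5.
$$
The next lemma is the induction step.

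\begin{lemma}\label{l:step}
There is a constant $N_*$ with the following property. Let $R$ be $\gamma$-flat for some
$\gamma\le\gamma_0$. Let $s$ and $r$ be positive integers such that $N:=R/r\ge N_*$ and
$N^\sigma\le r/s\le N$. If ${\sf T}(s,\sqrt{sR})$ and ${\sf T}(r,\sqrt{rR})$ hold, then
${\sf T}(r',\sqrt{r'R})$ holds with $r'=\lfloor rN^a\rfloor$, for $a=a_1$ or for $a=a_2$.
\end{lemma}

\pf Throughout the proof, $N$ is taken larger than a constant whenever needed. Set
$$
W:=\sqrt{rR}=r\sqrt N,\qquad W_1:=WN^\varepsilon.
$$
Consider an annulus $U$ of width $30W_1$, and an exploration whose cluster $\C$ crosses $U$ with
probability at least $\frac34$. We will find $a\in\{a_1,a_2\}$, not depending on $U$ or on the
exploration, such that
\begin{equation}\label{e:goal}
P\big(\kappa_r(\C\cap U)\ge N^{da}\big)\ge cN^{\varepsilon-0.4a}.
\end{equation}
This is enough. Indeed, on this event $\kappa_{r'}(\C\cap U)\ge1$ by \eqref{e:kappa}. Lemma
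\ref{l:layers}(2) then gives ${\sf T}(r',CWN^{0.4a})$, and $\sqrt{r'R}\ge\frac12WN^{a/2}$ is larger
than this width.

We call middle of $U$ the set of points at distance at least $13W_1$ from its complement. The
dichotomy bears on the quantity
$$
\tau:=r^{-d}\sum_{|y|\le2r}P\big(X_y^s\hbox{ meets }\C(X_0^s;\L_{B_{12W_1}})\big),
$$
where the two probes are independent.

\bigskip

{\it First case: $\tau\ge N^{-\beta}$}. Let $\C':=\C(X_0^s;\L_{B_{12W_1}})$ and
$$
\xi:=r^{-d}\sum_{|y|\le2r}P(X_y^s\hbox{ meets }\C'\,|\,\C').
$$
Then $\xi\le5^d$ and $E[\xi]=\tau$. Moreover $\kappa_r(\C'\cap B_{3r})\ge\xi$ by \eqref{e:kappa}.
Hence
\begin{equation}\label{e:blob}
P\big(\kappa_r(\C'\cap B_{3r})\ge\tfrac12N^{-\beta}\big)\ge cN^{-\beta}.
\end{equation}

We have $\sqrt{sR}\le WN^{-\sigma/2}$ and $r=WN^{-1/2}$. So the middle of $U$ contains
$J\ge cN^{\sigma/2}$ annuli $U_1,\dots,U_J$ of width $\sqrt{sR}$ at mutual distance at least $14r$.
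By ${\sf T}(s,\sqrt{sR})$, for each $j$,
$$
P(\kappa_s(\C\cap U_j)\ge1)\ge\tfrac34-\tfrac12=\tfrac14.
$$
Let $U_j^+$ be the $6r$-neighbourhood of $U_j$. Let $\mathcal F_j$ be the collection of sets $A$
with $\kappa_r(A\cap U_j^+)\ge\frac12N^{-\beta}$. If $z$ is within distance $3s$ of $U_j$, then
$B_{12W_1}(z)\subset U$ and $B_{3r}(z)\subset U_j^+$. By \eqref{e:blob}, Lemma \ref{l:glue} applies
at scale $s$ to $U_j\subset U$, with $\lambda=cN^{-\beta}$. It gives
$P(\C\in\mathcal F_j)\ge cN^{-3\beta}$.

The number of indices $j$ with $\C\in\mathcal F_j$ is at most $J$ and has mean at least
$cN^{-3\beta}J$. So it exceeds half of this bound with probability at least $cN^{-3\beta}$. The
sets $U_j^+$ are at mutual distance at least $2r$, so on this event
$$
\kappa_r(\C\cap U)\ge cN^{\sigma/2-4\beta}\ge N^{\sigma/4}=N^{da_1}.
$$
Since $\varepsilon+3\beta\le0.4a_1$, this is \eqref{e:goal} with $a=a_1$.

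\bigskip

{\it Second case: $\tau<N^{-\beta}$}. We first check that
\begin{equation}\label{e:one}
P\big(\kappa_r(\C(X_0^s;\L_{B_{8W_1}}))\ge1\big)\ge N^{-\varepsilon}.
\end{equation}
Since $R/s\le N^2$, Lemma \ref{l:flat}(1) shows that this cluster leaves $B_{W_1}$ with probability
at least $cN^{-4\gamma_0}\ge2N^{-\varepsilon}$. By ${\sf T}(r,W)$ and Lemma \ref{l:layers}(1),
applied to $B_{W_1}\setminus B_s$, it does so while having $\kappa_r<1$ with probability at most
$2^{-\lfloor N^\varepsilon/5\rfloor}\le N^{-\varepsilon}$. This proves \eqref{e:one}.

We now show that an $r$-probe collects many such clusters. Let $Z$ be the walk which generates
$X_0^r$. Put $n=\lfloor N^{\beta/d}\rfloor$ and $t_i=i\lfloor r^2/(2n)\rfloor$ for $0\le i<n$. Let
$Y_i$ be the $s$-probe generated by $Z$ from time $t_i$ on. Let $G_i$ be the event that $Z$ stays
in $B_{r/2}$ until time $t_i$. Then $P(G_i)\ge c$, and $Y_i\subset X_0^r$ on $G_i$.

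Let $\Lambda=B_{10W_1}$, and let $\Se$ be the process of $r$-seeds anchored in $B_{9W_1}$, with
intensity $m$. Let $\mathcal E_i$ be the set of all possible such seeds which meet
$\C(Y_i;\L_\Lambda\setminus\Se)$. Define a random function on seeds by
$$
f_i:=\frac{\1_{G_i}\1_{\mathcal E_i}}{\max(1,m(\mathcal E_i))}.
$$
Its integral against $m$ is $\1_{G_i}(m(\mathcal E_i)\wedge1)$. We use \eqref{e:one} at time $t_i$
and argue as for \eqref{e:seedless}. This gives
\begin{equation}\label{e:first}
E\int f_i\,{\rm d}m\ge cN^{-\varepsilon}.
\end{equation}

Let $i<j$. We have
$\int f_if_j\,{\rm d}m\le\1_{G_j}(m(\mathcal E_i\cap\mathcal E_j)\wedge1)$. The sets $\mathcal E_i$
are independent of $\Se$. If $\Se$ has a point in $\mathcal E_i\cap\mathcal E_j$, then $Y_j$ meets
$\C(Y_i;\L_\Lambda)$. Hence
$$
E\int f_if_j\,{\rm d}m\le2P\big(G_j,\ Y_j\hbox{ meets }\C(Y_i;\L_\Lambda)\big).
$$
At least $r^2/(4n)$ steps separate the end of $Y_i$ from $t_j$. So, given the walk up to the end
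of $Y_i$, the point $Z_{t_j}$ takes each value with probability at most $Cn^{d/2}r^{-d}$. On $G_j$
we have $|Z_{t_j}-Z_{t_i}|\le r$ and $\Lambda\subset B_{12W_1}(Z_{t_i})$. It follows that
\begin{equation}\label{e:second}
E\int f_if_j\,{\rm d}m\le Cn^{d/2}\tau\le C/n.
\end{equation}

Set $f=\sum_if_i$. The integral $\int f\,{\rm d}m$ is at most $n$, so by \eqref{e:first} it is at
least $cnN^{-\varepsilon}$ with probability at least $cN^{-\varepsilon}$. By \eqref{e:second} and
$\int f_i^2\,{\rm d}m\le1$, we have $E\int f^2\,{\rm d}m\le Cn$. By Markov's inequality, with
probability at least $cN^{-\varepsilon}$ we have both
$$
\int f\,{\rm d}m\ge cnN^{-\varepsilon}\qquad\hbox{and}\qquad\int f^2\,{\rm d}m\le CnN^\varepsilon.
$$
On this event, the Cauchy--Schwarz inequality gives $m(f>0)\ge cnN^{-3\varepsilon}$. Every seed
with $f>0$ meets $\C(X_0^r;\L_\Lambda)$. By Lemma \ref{l:seeds}(3), and since
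$\beta/d-3\varepsilon>da_2$,
\begin{equation}\label{e:collect}
P\big(\kappa_r(\C(X_0^r;\L_{B_{10W_1}}))\ge N^{da_2}\big)\ge cN^{-\varepsilon}.
\end{equation}

Finally, choose an annulus $U_1$ of width $W$ in the middle of $U$. By ${\sf T}(r,W)$, we have
$P(\kappa_r(\C\cap U_1)\ge1)\ge\frac14$. Apply Lemma \ref{l:glue} at scale $r$ to $U_1\subset U$,
with the collection of sets $A$ such that $\kappa_r(A\cap U)\ge N^{da_2}$. By \eqref{e:collect} we
can take $\lambda=cN^{-\varepsilon}$. We get
$P(\kappa_r(\C\cap U)\ge N^{da_2})\ge cN^{-3\varepsilon}$. This is \eqref{e:goal} with $a=a_2$,
since $4\varepsilon=0.4a_2$. $\Box$

\begin{proposition}\label{p:thick}
Let $N_0$ be larger than a constant, and let $R$ be large enough in terms of $N_0$. If $R$ is
$\gamma$-flat for some $\gamma\le\gamma_0$, then there is an integer $r$ such that
$\sqrt{N_0}\le R/r\le N_0$ and ${\sf T}(r,\sqrt{rR})$ holds.
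\end{proposition}

\pf We build an increasing list of integers $t$ for which ${\sf T}(t,\sqrt{tR})$ holds, and in
which the successor of each $t$ is at most $t(R/t)^{a_1}$. By \eqref{e:base}, we can start with
$1,2,\dots,\lfloor R^{1/(2d)}\rfloor$.

Let $r$ be the last element of the list, and suppose that $N:=R/r>N_0$. Since
$r\ge R^\sigma\ge N^\sigma$, there is a largest element $s$ with $s\le rN^{-\sigma}$. Its successor
exceeds $rN^{-\sigma}$. Therefore
$$
r/s\le N^\sigma(R/s)^{a_1}=N^{\sigma+a_1}(r/s)^{a_1},
$$
which implies $r/s\le N$. Lemma \ref{l:step} provides the next element $r'$, and $r'>r$ if $N_0$
is large. We stop as soon as $R/r\le N_0$. At that time $R/r\ge N_0^{1-a_1}\ge\sqrt{N_0}$. $\Box$

\section{Proof of Theorem \ref{t:criterion}}\label{s:criterion}

We will find $\gamma>0$ and $R_0$, depending only on $d$ and $I$, such that the conclusion of the
theorem holds at every $\gamma$-flat $R\ge R_0$. This is enough. Indeed, suppose that
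$\pi(R)>R_0^\gamma R^{-\gamma}$, and let $R'$ maximize $k^\gamma\pi(k)$ over $1\le k\le R$. Then
$R'$ is $\gamma$-flat and $R_0<R'\le R$. The conclusion for $R'$ implies the conclusion for $R$.

The parameters are chosen in the following order: a large integer $N_0$, then a small $\delta>0$,
then $\gamma\le\gamma_0$ small and $R_0$ large. Let $R\ge R_0$ be $\gamma$-flat, and let $r$ be
given by Proposition \ref{p:thick}. Set
$$
N=R/r,\qquad K=N_0^{4d},\qquad s=\lfloor R/K\rfloor,\qquad t=\lfloor s/2\rfloor,\qquad
k=\lfloor N^{1/5}\rfloor.
$$
We take $\gamma$ and $R_0$ such that Lemma \ref{l:flat}(2) gives $q(s,R/10)\ge1-\delta$. Call a
loop {\it long} if it has at least $r^2$ steps, and call a cluster {\it heavy} if it contains a
long loop. For $N_0$ large, $r$-seeds are long and $s$-seeds are not.

For $u\in\Z^d$, let $Y_u$ be an $s$-probe started uniformly in $B_t(u)$, all these probes being
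independent. Let $\mathcal K_u$ be the collection of heavy clusters of $\L_{B_R(u)}$ which meet
$Y_u$.

\begin{lemma}\label{l:exist}
We have $P(\mathcal K_u=\emptyset)\le\delta+k2^{-k}+e^{-c_0k}$.
\end{lemma}

\pf Let $z$ be the starting point of $Y_u$, and let $\C=\C(Y_u;\L_{B_R(u)})$. With probability at
least $1-\delta$, the set $\C$ is not contained in $B_{R/10}(z)$. We have
$k^2\sqrt{rR}\le RN^{-1/10}$. So for $N_0$ large, $B_{R/10}(z)\setminus B_s(z)$ contains $k$ annuli
centred at $z$, of width $2k\sqrt{rR}$, at mutual distance at least $2r$. Apply Lemma
\ref{l:layers}(1) to each of them. Outside an event of probability $\delta+k2^{-k}$, we get
$\kappa_r(\C\cap B_{R/10}(z))\ge k$.

If $\mathcal K_u$ is empty, then $\C$ equals the cluster $\C^0$ formed with the loops which are
not long, and no $r$-seed in $B_R(u)$ meets $\C^0$. Given $\C^0$ with
$\kappa_r(\C^0\cap B_{R/10}(z))\ge k$, the latter event has probability at most $e^{-c_0k}$, by
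Lemma \ref{l:seeds}(3). $\Box$

\begin{lemma}\label{l:unique}
Let $u'\ne u$ with $|u'-u|\le t$. The probability that the clusters in
$\mathcal K_u\cup\mathcal K_{u'}$ are not all contained in one cluster of $\L_{B_{4R}(u)}$ is at
most $CK^{1/4-d/2}$.
\end{lemma}

\pf Denote this probability by $\eta$. For a fixed difference $u'-u$, it does not depend on $u$.
Let $\Lambda=B_{3R}$, and let $\Phi$ be the number of heavy clusters of $\L_\Lambda$. It is at most
the number of long loops in $\Lambda$, which is a Poisson variable with mean at most
$C(R/r)^d\le CK^{1/4}$. So $E[\Phi^2]\le CK^{1/2}$.

Adding an $s$-seed never increases $\Phi$. It decreases $\Phi$ if the seed meets two heavy
clusters. Suppose that $u\in B_R$ and that the event of the lemma occurs. Then $Y_u\cup Y_{u'}$
meets two distinct heavy clusters of $\L_\Lambda$, because
$B_R(u)\cup B_R(u')\subset\Lambda\subset B_{4R}(u)$. By Lemma \ref{l:seeds}(2), the law of
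$(Y_u,Y_{u'})$ is at most $C$ times the law of the two probes of an $s$-seed anchored at $u$. So an
independent seed anchored at $u$ decreases $\Phi$ with probability at least $c\eta$.

Let $M$ be the number of $s$-seeds of $\L$ anchored in $B_R$. It is a Poisson variable, with mean
$\bar M\ge cK^d$. By the Mecke formula, ${\rm Cov}(\Phi,M)$ is the integral over these seeds of the
mean change in $\Phi$ caused by adding the seed. Hence
$$
c\eta\bar M\le-{\rm Cov}(\Phi,M)\le\sqrt{E[\Phi^2]\,\bar M}\le CK^{1/4}\sqrt{\bar M}.\qquad\Box
$$

\bigskip

Consider the grid $t\Z^2\times\{0\}^{d-2}$. Orient each of its edges from $u$ to $u'$ in the
positive direction. Call the edge good if $\mathcal K_u$ and $\mathcal K_{u'}$ are both nonempty
and all their clusters lie in one cluster of $\L_{B_{4R}(u)}$. Call an edge of the coarser grid
$Kt\Z^2\times\{0\}^{d-2}$ open if the $K$ edges along it are good. By Lemmas \ref{l:exist} and
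\ref{l:unique}, a coarse edge fails to be open with probability at most
\begin{equation}\label{e:fail}
2K\big(\delta+k2^{-k}+e^{-c_0k}\big)+CK^{5/4-d/2}.
\end{equation}
We have $K=N_0^{4d}$, $k\ge\lfloor N_0^{1/10}\rfloor$ and $d\ge3$. So \eqref{e:fail} can be made
arbitrarily small by choosing $N_0$ large and then $\delta$ small.

The state of a coarse edge depends only on the probes along it and on the loops contained in its
$4R$-neighbourhood. Since $Kt\ge R/4$, the open edges form a finitely dependent percolation on a
copy of $\Z^2$, with a range bounded by an absolute constant. By the theorem of Liggett, Schonmann
and Stacey \cite{LSS}, such a process percolates once its marginals are close enough to $1$. Along
an infinite path of open edges, all the clusters in the collections $\mathcal K_u$ are connected
to each other. They are connected by loops contained in balls $B_{4R}(u)$ with
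$u\in\Z^2\times\{0\}^{d-2}$. These loops have diameter at most $8R$ and lie in the required slab.
The resulting cluster is infinite, since it meets each probe along the path. $\Box$

\section{Proof of Theorem \ref{t:main} and Corollary \ref{c:mixed}}\label{s:end}

If $\theta=0$, Theorem \ref{t:criterion} gives $\pi(R)\le CR^{-\gamma}$ for all $R$, with constants
which are uniform for $\alpha\in I$ and $p\in[0,1)$. The event defining $\pi(R)$ depends only on
the loops meeting $B_R$, and their $\mu$-mass is at most $CR^d$. So $\pi(R)$ is continuous in
$(\alpha,p)$. The bound therefore passes to limits of parameters, and it implies $\theta=0$ there.
This proves Corollary \ref{c:mixed}(1). If $\theta>0$, then $\pi(R)\ge\theta>CR^{-\gamma}$ for
$R=\lfloor(C/\theta)^{1/\gamma}\rfloor+1$, and Theorem \ref{t:criterion} gives Corollary
\ref{c:mixed}(2).

Now take $p=0$ and $I=[\alpha_c/2,\alpha_c]$. Letting $\alpha$ increase to $\alpha_c$, we get
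$\pi_{\alpha_c}(R)\le CR^{-\gamma}$. By monotonicity, the same bound holds for all
$\alpha\le\alpha_c$. A cluster with more than $(2R+1)^d$ vertices is not contained in $B_R$, which
gives the bound on the volume. Finally, the soup at intensity $\alpha>\alpha_c$ is obtained from
the critical one by adding an independent soup at intensity $\alpha-\alpha_c$. Hence
$$
\theta(\alpha)\le\pi_\alpha(R)\le CR^{-\gamma}+C(\alpha-\alpha_c)R^d.
$$
We take $R=\lceil(\alpha-\alpha_c)^{-1/(d+\gamma)}\rceil$ when $\alpha-\alpha_c\le1$. The bound is
trivial otherwise. $\Box$

\end{document}
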